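\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\renewcommand{\O}{\mathcal O}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The essential image of the field-of-norms functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K=k((t))$, where $k$ is a perfect field of characteristic $p$.
Let $G$ be an infinite compact group of automorphisms of $\K$, with
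ramification subgroups $G_n$ in lower numbering. We prove that $G$ is
the Galois group of an arithmetically profinite extension $L/K$ of a
local field, acting on its field of norms, if and only if
$\sum_n(G:G_n)^{-1}$ diverges. The extension $L/K$, which may have
characteristic $0$ or $p$, is determined up to a unique isomorphism.
No restriction is imposed on $p$, on $k$ or on the structure of $G$.
The proof is a descent through truncated valuation rings, in which the
relation between $p$ and the uniformiser is corrected at every step.
As applications, we characterise the groups $\Gamma_K(p)$ among the
extensions of the filtered group $\Gamma_{\K}(p)$, and we obtain a
non-abelian form of Sen's congruences.
\end{abstract}
\maketitle

\section*{Introduction}

We fix a prime $p$. A \emph{local field} is a complete discrete
valuation field $K$ whose residue field is perfect of characteristic
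$p$. Its absolute Galois group is $\Gamma_K$, with maximal pro-$p$
quotient $\Gamma_K(p)$ and upper ramification subgroups
$\Gamma_K^{(v)}$. All isomorphisms of fields respect the valuation
rings.

\subsection{Motivation}

By the theorems of Mochizuki \cite{Mo} and Abrashkin \cite{Ab1}, a
local field with finite residue field is determined by its Galois group
together with the ramification filtration. This filtration is most
accessible for the field $\K=k((t))$, cf.\,\cite{Ab3}. Other local
fields $K$ are reached through the field-of-norms functor of Fontaine
and Wintenberger. That functor presents $\Gamma_K$ as the group of all
lifts to $\K_{sep}$ of a group $G$ of automorphisms of $\K$. This is
how the explicit results in characteristic $p$ are carried over to
mixed characteristic in \cite{Ab2}. We determine exactly which groups
$G$ occur in this way.

\subsubsection{The problem}

For $g\in\Aut\K$, set $i(g)=v_{\K}(gt/t-1)$ if $g$ acts trivially on
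$k$, and $i(g)=-1$ otherwise. For a subgroup $G\subset\Aut\K$, let
$G_x=\{g\in G\mid i(g)\ge x\}$. These filtrations define the topology
of $\Aut\K$. Thus $G$ is compact iff it is closed and all $G_n$ have
finite index.

\begin{definition}
A compact subgroup $G\subset\Aut\K$ is \emph{APF} if
$$\sum_{n\ge1}\frac1{(G:G_n)}=\infty\,,\qquad\text{equivalently,}\qquad
\int_G i(g)\,dg=\infty\,,$$
where $dg$ is the Haar measure of total mass $1$.
\end{definition}

A Galois extension $L/K$ of a local field is APF (arithmetically
profinite) if all upper ramification subgroups of $\Gal(L/K)$ are open.
If such an extension is infinite, its field of norms $X(L/K)$ is a
local field of characteristic $p$, and $\Gal(L/K)$ is an APF group of
automorphisms of $X(L/K)$, cf.\,\cite{W2}.
\medskip

{\sc Question.} Does every infinite APF group of automorphisms come
from an extension of a local field?
\medskip

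The difficulty is that $\K^G=k$ for every infinite $G\subset\Aut_k\K$.
The field $K$ has to be produced from nothing but power series over
$k$, and it may have characteristic $0$.

\begin{Main}
The correspondence $L/K\mapsto(X(L/K),\Gal(L/K))$ is an equivalence
between the following categories, in both of which the morphisms are
the isomorphisms:

{\rm --} infinite Galois APF extensions of local fields;

{\rm --} pairs $(\K,G)$, where $\K$ is a local field of characteristic
$p$ and $G\subset\Aut\K$ is an infinite APF group.
\end{Main}

\subsubsection{Earlier results}

The problem has its origin in Sen's congruences \cite{Sen} and in
Fontaine's talk \cite{Fo}. Wintenberger solved it for $G\simeq\Z_p$ and
for abelian $p$-adic Lie groups \cite{W1,W3}, and Laubie \cite{La}
continued the study of $p$-adic Lie groups. For finite $k$, Keating
\cite{Ke2} treated all closed abelian subgroups of $\Aut_k\K$ by
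reduction to Wintenberger's theorem. (These papers also allow finite
separable embeddings as morphisms.) The published results known to us
all assume that $G$ is abelian or $p$-adic analytic. APF groups need
not be either, cf.\,\cite{Fe}. Our proof does not use these results.

The APF condition is a real restriction. It fails for the Nottingham
group over a finite field. It also fails for the group of all
automorphisms of a one-dimensional formal group of finite height
$h\ge2$ over $\bar{\mathbb F}_p$, where $(G:G_n)$ grows like $n^h$.

\subsubsection{Consequences}

The theorems of Mochizuki and Abrashkin describe the isomorphisms
between filtered Galois groups. Theorem \ref{T5.2} adds an existence
statement. It recognises the groups $\Gamma_K(p)$, in both
characteristics, among the extensions of $\Gamma_{\K}(p)$, by a
condition on the filtration alone. We also find that Artin's
integrality theorem holds for all APF groups of wild automorphisms
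(Corollary \ref{C5.3}).

\subsection{The content of the paper}

The main case is $G=G_1$. Choose open normal subgroups
$G=H_0\supset H_1\supset\dots$ which refine the ramification
filtration and have successive indices $p$. We must construct the
fields $K_n=L^{H_n}$.
\medskip

a) In Section \ref{S1} we introduce \emph{models} of level $n$. They are
actions of $G/H_n$ on truncated valuation rings, and are meant to
approximate $K_n$. A truncation of $\K$ gives a short model of each
level.
\medskip

b) In Section \ref{S2} we lift a generator of $H_{n-1}/H_n$ to an
automorphism $z$ of $W(k)[[T]]$. Its points of period $p$ form a
valuation ring, on which $z$ has order exactly $p$. The key fact is
Proposition \ref{P2.3}: an automorphism which nearly commutes with $z$
acts on the $z$-invariants of this ring with an increased precision.
\medskip

c) In Section \ref{S3} we use this to pass from level $n$ to level
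$n-1$. If $z$ has ramification number $i$, then a step gains $(p-1)i$
in precision and loses $i$. For $p=2$ these amounts cancel, so we
extract a further gain from three consecutive steps. The sum of the
gains diverges when $G$ is APF. Hence there are arbitrarily long models
of every level.
\medskip

d) In Section \ref{S4} we pass to the limit, prove full faithfulness
and descend the residue field. Section \ref{S5} contains the
applications.
\medskip

Several ingredients come from elsewhere. Our truncations are those of
Deligne \cite{De}, written in coordinates. The periodic points in b)
are the tool of Lubin's proof \cite{Lu} of Sen's congruences, and
Keating \cite{Ke1} studied the fields they generate by means of
Deligne's theory. The passage to the limit is a variant of the
compactness argument of \cite{Ke2}.

\section{Truncated actions}\label{S1}

\subsection{The ring $S$ and its automorphisms}\label{S1.1}

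Let $S=W(k)[[T]]$. For $w\ge1$, let $\A_w$ be the group of continuous
$W(k)$-automorphisms $\gamma$ of $S$ with $\gamma T\in T+T^{w+1}S$.
It is normal in $\A:=\A_1$. If $\gamma\in\A_w$ then
$(\gamma-1)T^aS\subset T^{a+w}S$ for all $a\ge0$.

For an ideal $I\subset S$ and $\gamma,\gamma'\in\A$, we write
$$\gamma\equiv\gamma'\ [I]\qquad\text{if}\qquad
\gamma T-\gamma'T\in TI\,.$$
In this case $(\gamma-\gamma')T^aS\subset T^aI$ for all $a\ge0$.
Since $\gamma\gamma'-\gamma'\gamma$ is the commutator of the operators
$\gamma-1$ and $\gamma'-1$, we have
\begin{equation}\label{E1.1}
\gamma\gamma'\equiv\gamma'\gamma\ [T^{w+w'}S]\qquad
\text{for }\gamma\in\A_w,\ \gamma'\in\A_{w'}\,.
\end{equation}

Call $E\in S$ an \emph{Eisenstein series} if $E(0)\in pW(k)^\times$.
The choice $E=p$ is allowed. Then $S/ES$ is a complete discrete
valuation ring with uniformiser $T$ and residue field $k$. Every such
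ring with a chosen uniformiser has this form. Let $v_E$ be the
pull-back of the valuation to $S$, so that $(E,T^r)=\{v_E\ge r\}$. Then
\begin{equation}\label{E1.2}
(E,T^{r+w})\cap T^wS=T^w(E,T^r)\,.
\end{equation}
The ideal $(E,T^r)$ has colength $r$. So for another Eisenstein series
$E'$,
\begin{equation}\label{E1.3}
v_E(E')\ge r\quad\Longrightarrow\quad(E',T^r)=(E,T^r)\,.
\end{equation}

Let $J=(E,T^r)$ with $1\le r\le\infty$, where $T^\infty=0$. Denote by
$\A(J)$ the image in $\Aut(S/TJ)$ of the stabiliser of $J$ in $\A$.
The preimages of $\alpha\in\A(J)$ are called its \emph{lifts}. They
form one class of $\A$ for the relation $\equiv\ [J]$. The \emph{depth}
of $\alpha$ is $\min\{r,v_E(\gamma T/T-1)\}$, where $\gamma$ is any
lift. If the depth is $i<r$, then there is a lift with
$\gamma T\in T+T^{i+1}S^\times$. Such a lift will be called
\emph{good}.

\subsection{Models}\label{S1.2}

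Let $G=G_1$ be an infinite compact group of automorphisms of
$\K=k((t))$. Each $G_j/G_{j+1}$ is a finite $p$-group, central in
$G/G_{j+1}$. So we can refine the filtration $\{G_j\}$ to a chain of
open normal subgroups
$$G=H_0\supset H_1\supset H_2\supset\dots\,,\qquad(H_{n-1}:H_n)=p\,.$$
The group $H_{n-1}/H_n$ is central in $G/H_n$. On
$H_{n-1}\setminus H_n$ the function $i(g)$ has a constant value $i_n$.
We have $i_1\le i_2\le\dots$ and $i_n\to\infty$, and
\begin{equation}\label{E1.4}
G\text{ is APF}\quad\Longleftrightarrow\quad
\sum_{n\ge1}i_n/p^n=\infty\,.
\end{equation}

Write $gt=tf_g(t)$ with $f_g\in k[[T]]$. Let $\sigma$ raise the
coefficients of a series to the $p$-th power, and set
$c_n=\lfloor i_{n+1}/p\rfloor$.

\begin{definition}
A \emph{model} of level $n\ge0$ and length $r$ consists of an ideal
$J=(E,T^r)$ and a homomorphism $\rho:G/H_n\to\A(J)$ such that:
\medskip

{\bf M1)} if $g\notin H_n$ then $\rho(g)$ has depth $\min\{r,i(g)\}$;
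\medskip

{\bf M2)} for $c=\min\{r,c_n\}$ we have $v_E(p)\ge c$, and all lifts
$\gamma$ of $\rho(g)$, $g\in G$, satisfy
$\gamma T/T\equiv\sigma^{-n}f_g\bmod(p,T^c)$.
\end{definition}

A model of infinite length is an action of $G/H_n$ on the valuation
ring $S/ES$. This action is faithful by {\bf M1}.

\begin{Lem}\label{L1.1}
There is a model of level $n$ and length $i_{n+1}$.
\end{Lem}

\begin{proof}
Take $E=p$, and let $g$ act on $k[[T]]$ by
$T\mapsto T\,\sigma^{-n}f_g$. The group $H_n\subset G_{i_{n+1}}$ acts
trivially modulo $T^{i_{n+1}+1}$.
\end{proof}

\section{The valuation ring attached to an automorphism}\label{S2}

In this section we fix $i\ge1$ and $z\in\A$ with
$zT\in T+T^{i+1}S^\times$. Set $\Delta=z-1$. There are integers $b_j$,
with $b_1=1$, such that
\begin{equation}\label{E2.1}
z^p-1=\Delta^p+p\sum_{1\le j<p}b_j\Delta^j\,.
\end{equation}

\subsection{Points of period $p$}\label{S2.1}

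\begin{Lem}[cf.\,\cite{Lu}]\label{L2.1}
The quotient $E_z=(z^pT-T)/(zT-T)$ is an Eisenstein series, and
$v_{E_z}(p)\ge(p-1)i$. The automorphism $z$ preserves $E_zS$ and
induces an automorphism of order $p$ of $S/E_zS$.
\end{Lem}

\begin{proof}
We have $\Delta^jT\in T^{1+ji}S$. So \eqref{E2.1} gives
$E_z\in pS^\times+T^{(p-1)i}S$, which proves the first sentence. The
ideal generated by $(z^p-1)S$ equals $T^{i+1}E_zS$ and is $z$-stable.
Hence $E_zS$ is $z$-stable. On the quotient, $z^p$ fixes $T$ and $z$
does not.
\end{proof}

Set $v=v_{E_z}$, $J_m=(E_z,T^m)$ and $\O=S/E_zS$. Let $\pi\in\O$ be the
image of $T$. Introduce
$$U=\prod_{0\le j<p}z^jT\in T^p(1+T^iS)\,,\qquad
\bar S=W(k)[[U]]\subset S\,.$$
The image of $U$ is the norm of $\pi$. Therefore $\bar S$ maps onto the
ring $\bar\O$ of $z$-invariants of $\O$. The kernel is generated by an
Eisenstein series $\bar E\in\bar S$, and $v=p\,v_{\bar E}$ on $\bar S$.
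Also $\bar S\cap T^{pa}S=U^a\bar S$. The notions of Sect.\,\ref{S1.1}
apply to $(\bar S,U)$, and we write $\bar\A$, $\bar\A_w$ for the
corresponding groups. Finally, set
$$\lambda(m)=m+(p-1)\min\{m,i\}\,.$$
Note that $\lambda(m+d)\ge\lambda(m)+d$ for $d\ge0$.

\begin{Lem}\label{L2.2}
{\rm a)} For $\gamma\in\A$, we have
$v(\gamma U-U)=\sum_{0\le j<p}v(\gamma T-z^jT)$. In particular, if
$\gamma\equiv z^j\ [J_m]$ for some $j$, then
$v(\gamma U-U)\ge p+\lambda(m)$.

{\rm b)} If $f\in S$ and $v(zf-f)\ge s+i$, then $f\in\bar S+J_s$.
\end{Lem}

\begin{proof}
a) Write $U=P(T)$. The series $P(Y)-P(\pi)\in\O[[Y]]$ has Weierstrass
degree $p$ and the $p$ distinct roots $z^j\pi$. So it is a unit times
$\prod_j(Y-z^j\pi)$. Substitute the image of $\gamma T$ for $Y$. For
the second assertion, use that the difference of two distinct roots has
valuation $i+1$.

b) Write the image of $f$ as $\sum_{0\le j<p}a_j\pi^j$ with
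$a_j\in\bar\O$. For $0<j<p$, the element $a_j(z\pi^j-\pi^j)$ has
valuation $v(a_j\pi^j)+i$. The finite ones among these numbers are
distinct modulo $p$. So all of them are $\ge s+i$.
\end{proof}

\subsection{Automorphisms which nearly commute with $z$}\label{S2.2}

\begin{Prop}\label{P2.3}
Let $m\ge1$ and $m'=m+(p-1)i$. Suppose $\gamma\in\A$ satisfies
$\gamma^{-1}z\gamma\equiv z\ [T^iJ_m]$. Then:

{\rm a)} $\gamma J_l=J_l$ for all $l\le m'$;

{\rm b)} there is $\bar\gamma\in\bar\A$ such that
$\gamma U-\bar\gamma U\in T^pJ_{m'}$.
\end{Prop}

\begin{proof}
Set $z'=\gamma^{-1}z\gamma\in\A_i$ and $\Delta'=z'-1$.

a) By assumption, $(\Delta'-\Delta)T^aS\subset T^{a+i}J_m$ for all
$a\ge0$. We also have
$\Delta(T^aE_zS)\subset E_zS\cap T^{a+i}S=T^{a+i}E_zS$. It follows that
$\Delta$, and hence $\Delta'$, maps $T^aJ_m$ into $T^{a+i}J_m$. From
$$\Delta'^{\,j+1}T-\Delta^{j+1}T
=\Delta'(\Delta'^{\,j}T-\Delta^jT)+(\Delta'-\Delta)\Delta^jT$$
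we get by induction that $\Delta'^{\,j}T-\Delta^jT\in T^{1+ji}J_m$.
Now \eqref{E2.1} gives
$$z'^{\,p}T-z^pT\in T^{1+pi}J_m+pT^{1+i}J_m\,.$$
Since $v(p)\ge(p-1)i$ and $z^pT-T\in E_zS$, we obtain
$$v(z'^{\,p}T-T)\ge1+i+m'\,.$$
The element $z'^{\,p}T-T$ generates the same ideal as
$(z'^{\,p}-1)S=\gamma^{-1}(z^p-1)S$, namely
$T^{i+1}\gamma^{-1}(E_z)S$. So $v(\gamma^{-1}E_z)\ge m'$, and a)
follows from \eqref{E1.3}.

b) We have $z'\equiv z\ [J_{m+i}]$. So Lemma \ref{L2.2}a) gives
$v(z'U-U)\ge p+i+m'$. Also $z'U-U\in T^{p+i}S$. By \eqref{E1.2},
$z'U-U$ lies in $T^{p+i}J_{m'}$. This ideal is $\gamma$-stable by a).
Hence it contains
$$\gamma(z'U-U)=z(\gamma U)-\gamma U\,.$$
By Lemma \ref{L2.2}b), there is $y\in\bar S$ with
$v(\gamma U-y)\ge p+m'$. In particular $v(y-U)>p$. After changing $y$
by a multiple of $\bar E$, we may assume $y\in U+U^2\bar S$. Define
$\bar\gamma U=y$ and apply \eqref{E1.2}.
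\end{proof}

\section{Descent of models}\label{S3}

\subsection{One step}\label{S3.1}

Let $(J,\rho)$, with $J=(E,T^r)$, be a model of level $n\ge1$ and
finite length $r>i:=i_n$. Let $\mathcal E\subset\A$ be the group of all
lifts of elements of $\rho(G)$. Choose $h\in H_{n-1}\setminus H_n$ and
a good lift $z$ of $\rho(h)$. We use the notation of Section \ref{S2}
for this $z$.

\begin{definition}
Let $0\le w\le i$. The good lift $z$ has \emph{excess} $w$ if
$$z^p\equiv1\ [T^wJ]\qquad\text{and}\qquad
\gamma z\equiv z\gamma\ [T^wJ]\ \text{ for all }\gamma\in\mathcal E\,.$$
\end{definition}

Every good lift has excess $0$.

\begin{Prop}\label{P3.1}
Suppose $z$ has excess $w$. Set $m=r-i+w$, $\ell=\lambda(m)$,
$\bar r=\lceil\ell/p\rceil$ and
$\bar J=\bar S\cap J_\ell=(\bar E,U^{\bar r})$. Then $(E,T^m)=J_m$, and
there is a model $(\bar J,\bar\rho)$ of level $n-1$ and length $\bar r$
such that
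\begin{equation}\label{E3.1}
\gamma U-\bar\gamma U\in T^pJ_\ell
\end{equation}
whenever $\gamma$ lifts $\rho(g)$ and $\bar\gamma$ lifts $\bar\rho(g)$.
\end{Prop}

\begin{proof}
The congruence for $z^p$ gives $v_E(E_z)\ge m$. Hence
$J\subset(E,T^m)=J_m$ by \eqref{E1.3}.

Let $\gamma\in\mathcal E$. Both $z$ and $\gamma^{-1}z\gamma$ lie in
$\A_i$. So they are congruent modulo $T^wJ\cap T^iS=T^iJ_m$, and
Proposition \ref{P2.3} applies. As $\ell\le m+(p-1)i$, we see that
$\gamma$ acts on $S/T^pJ_\ell$, and that there is
$\bar\gamma\in\bar\A$ with $\gamma f-\bar\gamma f\in T^pJ_\ell$ for all
$f\in\bar S$. In particular, $\bar\gamma$ preserves $\bar J$. Since
$\bar S\cap T^pJ_\ell=U\bar J$, restriction to the subring
$\bar S/U\bar J$ of $S/T^pJ_\ell$ defines a homomorphism
$\mathcal E\to\bar\A(\bar J)$.

If $\gamma$ lifts an element of $\rho(H_{n-1})$, then
$\gamma\equiv z^j\ [J_m]$ for some $j$. Then $\gamma U-U\in T^pJ_\ell$
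by Lemma \ref{L2.2}a). We obtain
$\bar\rho:G/H_{n-1}\to\bar\A(\bar J)$ satisfying \eqref{E3.1}.
\medskip

$\bullet$ \emph{Condition} {\bf M1}. Let $g\notin H_{n-1}$, so that
$i(g)\le i<r$. Let $\gamma$ be a good lift of $\rho(g)$. For each $j$,
the element $z^{-j}\gamma\in\A_{i(g)}$ lifts $\rho(h^{-j}g)$, which has
depth $i(h^{-j}g)=i(g)$. So $\gamma T-z^jT\in T^{1+i(g)}S^\times$, and
Lemma \ref{L2.2}a) gives
\begin{equation}\label{E3.2}
v(\gamma U/U-1)=p\,i(g)\,.
\end{equation}
By \eqref{E3.1}, the depth of $\bar\rho(g)$ is $\min\{\bar r,i(g)\}$.
\medskip

$\bullet$ \emph{Condition} {\bf M2}. Let $c=\min\{\bar r,c_{n-1}\}$.
Then $c\le\min\{r,c_n\}$ and $pc\le i\le v(p)$. So $v_{\bar E}(p)\ge c$
and $J_{pc}=(p,T^{pc})$. Modulo this ideal, a lift $\gamma$ of
$\rho(g)$ satisfies
$$\gamma U/U\equiv(\gamma T/T)^p\equiv(\sigma^{1-n}f_g)(T^p)
\equiv(\sigma^{1-n}f_g)(U)\,.$$
By \eqref{E3.1}, $\bar\gamma U/U\equiv(\sigma^{1-n}f_g)(U)$ modulo
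$\bar S\cap J_{\min\{\ell,pc\}}=(p,U^c)$.
\end{proof}

\begin{remark}
For a model of infinite length we have $E_zS=ES$. The group $G/H_{n-1}$
acts on the ring of invariants $\bar\O$. The last two paragraphs of the
proof, with $\ell=\infty$, show that this is a model of level $n-1$ and
infinite length. Its uniformiser is the norm of the original one.
\end{remark}

\subsection{Lifts with positive excess}\label{S3.2}

Apply Proposition \ref{P3.1} with $w=0$, so that $m=r-i$. Fix an
integer $e\ge1$ with $d:=pe\le i$, and set
$$I=T^{p+d}J_\ell\,.$$
This ideal is $\mathcal E$-stable, and $\bar S\cap I=U^{1+e}\bar J$.

\begin{Lem}\label{L3.2}
{\rm a)} If $\varepsilon\in\A_d$ lifts an element of $\rho(H_{n-1})$,
then $\varepsilon U\equiv U\bmod I$.

{\rm b)} Let $\gamma,\bar\gamma$ be as in \eqref{E3.1}, and let
$\eta=\gamma U-\bar\gamma U$. Then for all $\bar\beta\in\bar\A_e$ we
have $\gamma(\bar\beta U)\equiv\bar\gamma\bar\beta U+\eta\bmod I$.
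\end{Lem}

\begin{proof}
a) The automorphism $\varepsilon$ is congruent to some $z^j$ modulo
$$J\cap T^dS=T^d(E,T^{r-d})\subset T^dJ_m\subset J_{m+d}\,.$$
By Lemma \ref{L2.2}a), $v(\varepsilon U-U)\ge p+\ell+d$. Also
$\varepsilon U-U\in T^{p+d}S$. Now use \eqref{E1.2}.

b) Write $\bar\beta U=U+Q(U)$, where $Q$ has order $\ge e+1$. Both
$\bar\gamma U$ and $\eta$ lie in $T^pS$. Therefore
$Q(\bar\gamma U+\eta)-Q(\bar\gamma U)\in\eta\,T^{pe}S\subset I$.
\end{proof}

The first consequence is that, after one step, highly ramified elements
commute to a higher precision than the length of the model.

\begin{Prop}\label{P3.3}
Suppose $g_1,g_2\in G_d$ commute modulo $H_{n-1}$. If
$\bar\gamma_1,\bar\gamma_2\in\bar\A_e$ lift $\bar\rho(g_1)$ and
$\bar\rho(g_2)$, then
$\bar\gamma_1\bar\gamma_2\equiv\bar\gamma_2\bar\gamma_1\ [U^e\bar J]$.
\end{Prop}

\begin{proof}
Choose lifts $\gamma_j\in\A_d$ of $\rho(g_j)$. By \eqref{E3.1} and
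\eqref{E1.2},
$$\eta_j:=\gamma_jU-\bar\gamma_jU\in T^pJ_\ell\cap T^{p+d}S
\subset I+T^{p+\ell}S\,.$$
Hence $\gamma_1$ and $\gamma_2$ fix $\eta_1$ and $\eta_2$ modulo $I$.
By Lemma \ref{L3.2}b),
$$\gamma_1\gamma_2U\equiv\bar\gamma_1\bar\gamma_2U+\eta_1+\eta_2\,,
\qquad
\gamma_2\gamma_1U\equiv\bar\gamma_2\bar\gamma_1U+\eta_1+\eta_2
\pmod I\,.$$
The left-hand sides are congruent, because
$\gamma_1\gamma_2=\gamma_2\gamma_1\varepsilon$ with $\varepsilon$ as in
Lemma \ref{L3.2}a). So
$\bar\gamma_1\bar\gamma_2U-\bar\gamma_2\bar\gamma_1U\in\bar S\cap I$.
\end{proof}

The next step converts this extra precision into excess.

\begin{Prop}\label{P3.4}
Let $n\ge2$, $g\in H_{n-2}\setminus H_{n-1}$ and $d\le i_{n-1}<\bar r$.
Suppose a good lift $\beta$ of $\rho(g)$ satisfies
$\beta z\equiv z\beta\ [T^dJ]$. Then $\bar\rho(g)$ has a good lift of
excess $e$.
\end{Prop}

\begin{proof}
By the assumption and \eqref{E1.1}, $\beta^{-1}z\beta$ is congruent to
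$z$ modulo
$$T^dJ\cap T^{d+i}S=T^{d+i}J_m\subset T^iJ_{m+d}\,.$$
Apply Proposition \ref{P2.3} with $m+d$ in place of $m$. It shows that
$\beta$ preserves $J_{\ell+d}$, and that
$v(\beta U-\bar\beta U)\ge p+\ell+d$ for some $\bar\beta\in\bar\A$.
This $\bar\beta$ lifts $\bar\rho(g)$, which has depth $i_{n-1}<\bar r$.
After changing $\bar\beta U$ by a multiple of $\bar E$, we may assume
that $\bar\beta$ is a good lift. Then $\beta U-\bar\beta U$ lies in
$T^{p+d}S$, hence in $I$. So
$$\beta f\equiv\bar\beta f\bmod I\qquad\text{for all }f\in\bar S\,.$$
Since $g^p\in H_{n-1}$, Lemma \ref{L3.2}a) gives
$\bar\beta^pU\equiv\beta^pU\equiv U\bmod I$. This means that
$\bar\beta^p\equiv1\ [U^e\bar J]$.

Next, $\beta-1$ maps $T^pJ_\ell$ into $I$. Indeed, it maps
$T^{p+\ell}S$ into $T^{p+\ell+d}S$, and it maps $T^pE_zS$ into
$T^pJ_{\ell+d}\cap T^{p+d}S=I$. Let $\bar\gamma$ be any lift of an
element of $\bar\rho(G)$, and take $\gamma$ and $\eta\in T^pJ_\ell$ as
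in Lemma \ref{L3.2}b). Then modulo $I$,
$$\beta\gamma U=\beta(\bar\gamma U)+\beta\eta
\equiv\bar\beta\bar\gamma U+\eta\,,\qquad
\gamma\beta U\equiv\gamma(\bar\beta U)
\equiv\bar\gamma\bar\beta U+\eta\,.$$
The element $g$ is central modulo $H_{n-1}$, and $\A_d$ is normal in
$\A$. So $\beta\gamma=\gamma\beta\varepsilon$ with $\varepsilon$ as in
Lemma \ref{L3.2}a). Therefore
$\bar\beta\bar\gamma\equiv\bar\gamma\bar\beta\ [U^e\bar J]$.
\end{proof}

\subsection{Existence of long models}\label{S3.3}

\begin{Thm}\label{T3.5}
If $G$ is APF, then for every $n\ge0$ there are models of level $n$ and
arbitrarily large length.
\end{Thm}

\begin{proof}
Define the \emph{weight} of a model of level $n$ and finite length $r$
to be $r/p^n$. Let $x_n$ be the supremum of the weights at level $n$.
Suppose $x_{n_0}<\infty$. By Proposition \ref{P3.1}, $x_n$ is then
finite, and so attained, for all $n\ge n_0$.

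Set $y_n=i_n/p^{n-1}$. By Lemma \ref{L1.1},
\begin{equation}\label{E3.3}
x_{n-1}\ge y_n\,.
\end{equation}
Proposition \ref{P3.1} applies to every model of level $n$ and weight
$\xi>y_n/p$. In its notation,
$$\ell\ge\lambda(r-i)+w=\min\{pr-pi,\ r+(p-2)i\}+w\,.$$
So a lift of excess $w$ produces a model of level $n-1$ and weight at
least
\begin{equation}\label{E3.4}
\min\{2\xi-y_n,\ \xi\}+w/p^n\,.
\end{equation}
It follows that $x_{n-1}\ge x_n$ for $n>n_0$: use \eqref{E3.3} if
$x_n\le y_n$, and \eqref{E3.4} otherwise.

Fix $n\ge n_0+3$. Set $x=x_n$, $D=x_{n-3}-x_n\ge0$ and
$w=\lfloor i_{n-2}/p^2\rfloor$. We claim that
\begin{equation}\label{E3.5}
8D\ge w/p^{n-2}\,.
\end{equation}
By \eqref{E3.3}, each of $y_n,y_{n-1},y_{n-2}$ is at most $x+D$. If
$x\le7D$, then $8D\ge y_{n-2}\ge w/p^{n-2}$. So we may assume $x>7D$,
and also $w\ge1$. Then $x-3D>(x+D)/p$. Therefore Proposition
\ref{P3.1} applies to all models of weight $\ge x-3D$ at the levels
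$n$, $n-1$ and $n-2$. Choose $g_1\in H_{n-2}\setminus H_{n-1}$ and
$g_2\in H_{n-3}\setminus H_{n-2}$. Start with a model of level $n$ and
weight $x$, and descend three times.
\medskip

1) By \eqref{E3.4}, the first step gives a model $(J',\rho')$ of level
$n-1$ and weight $\ge x-D$. We again denote its variable by $T$. Let
$z$ and $\beta$ be good lifts of $\rho'(g_1)$ and $\rho'(g_2)$. Since
$p^2w\le i_{n-2}$, Proposition \ref{P3.3} applies with $e=pw$. It gives
$\beta z\equiv z\beta\ [T^{pw}J']$.
\medskip

2) Use this $z$ for the second step. We get a model of level $n-2$ and
weight $\ge x-3D$. By Proposition \ref{P3.4} with $e=w$, the element
$g_2$ has a good lift of excess $w$ in this model.
\medskip

3) Use that lift for the third step. We get a model of level $n-3$ and
weight $\ge x-7D+w/p^{n-2}$.
\medskip

The last weight is at most $x_{n-3}=x+D$. This proves \eqref{E3.5}.
Summing over $n$, we find
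$$\sum_{n>n_0}\lfloor i_n/p^2\rfloor/p^n\le24\,x_{n_0}<\infty\,,$$
which contradicts \eqref{E1.4}.
\end{proof}

\section{Relation to the field of norms}\label{S4}

\subsection{Known properties}\label{S4.1}

Let $L/K$ be an infinite Galois APF extension with group $G$. The field
$X=X(L/K)$ is the inverse limit of its finite subextensions under the
norm maps. We use the following results of \cite[Sect.\,1--3]{W2}.
\medskip

{\bf F1)} $X$ is a local field of characteristic $p$. Neither $X$ nor
the APF property is affected by a finite change of the base field
inside $L$. The group $G$ acts faithfully on $X$. The Herbrand function
of $L/K$ equals $\varphi(x)=\int_0^x(G_0:G_s)^{-1}ds$. It is unbounded,
and $G_x=\Gal(L/K)^{(\varphi(x))}$.
\medskip

Suppose $G=G_1$. Choose $H_n$ as in Sect.\,\ref{S1.2}, and set
$K_n=L^{H_n}$. By {\bf F1} and Herbrand's theorem, each $g\notin H_n$
has ramification number $i(g)$ on $K_n$. Write the elements of $X$ as
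$x=(x_n)$ with $x_n\in K_n$.
\medskip

{\bf F2)} The residue field $k$ of $K$ is a coefficient field of $X$
via $a\mapsto([a^{1/p^n}])_n$. The map $x\mapsto x_n$ induces a ring
isomorphism
$\O_X/\mathfrak m_X^{c}\simeq\O_{K_n}/\mathfrak m_{K_n}^{c}$ for
$c\le(p-1)i_{n+1}/p$, in particular for $c=c_n$.
\medskip

{\bf F3)} The construction identifies $\Gamma_L$ with $\Gamma_X$, and
$\Gamma_K$ with the group of all lifts to $X_{sep}$ of elements of $G$.
Here $\Gamma_X^{(x)}=\Gamma_L\cap\Gamma_K^{(\varphi(x))}$.

\subsection{Passage to the limit}\label{S4.2}

Let $G=G_1\subset\Aut k((t))$ be infinite and APF. For a perfect field
$k'\supset k$, we let $G$ act $k'$-linearly on $k'((t))$.

\begin{definition}
A \emph{tower over $k'$} is a chain $K_0\subset K_1\subset\dots$ of
local fields with residue field $k'$, with compatible identifications
$\Gal(K_n/K_0)=G/H_n$ and norm-compatible uniformisers $\pi_n$, such
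that each $(\O_{K_n},\pi_n)$ is a model of level $n$ and infinite
length.
\end{definition}

\begin{Lem}\label{L4.1}
For a tower over $k'$, the field $L=\bigcup K_n$ is an APF extension of
$K_0$, and $t\mapsto(\pi_n)$ defines a $G$-equivariant isomorphism
$k'((t))\simeq X(L/K_0)$.
\end{Lem}

\begin{proof}
By {\bf M1}, the upper ramification number of the elements of
$H_{n-1}\setminus H_n$ is $i_n/p^{n-1}+(p-1)\sum_{l<n}i_l/p^l$. This
tends to infinity by \eqref{E1.4}. So $L/K_0$ is APF. Let
$\tau=(\pi_n)$. By {\bf M2} and {\bf F2}, we have
$g\tau/\tau\equiv f_g(\tau)\bmod\tau^{c_n}$ for all $n$. Since
$c_n\to\infty$, we get $g\tau=\tau f_g(\tau)$.
\end{proof}

\begin{Prop}\label{P4.2}
There is a tower over an algebraically closed field $\Omega\supset k$.
\end{Prop}

\begin{proof}
Fix a non-principal ultrafilter $\mathcal U$ on $\N$. Let $\O^{(j)}$,
$j\in\N$, be complete discrete valuation rings with uniformisers
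$\pi^{(j)}$ and a common perfect residue field $k'$. Form the
ultraproducts of their truncations, and set
$$\O=\varprojlim_m\ \prod\nolimits_{\mathcal U}
\O^{(j)}/(\pi^{(j)})^m\,.$$
The $m$-th term is a local ring whose maximal ideal is generated by
$\pi=(\pi^{(j)})$, with $\pi^m=0\ne\pi^{m-1}$. So $\O$ is a complete
discrete valuation ring with uniformiser $\pi$. Its residue field is
the ultrapower $k'^*$, which is perfect.

Fix $N$, and apply this to models of level $N$ whose lengths tend to
infinity (Theorem \ref{T3.5}). For each $m$, the finite group $G/H_N$
acts on almost all the rings $\O^{(j)}/(\pi^{(j)})^m$. Hence it acts on
$\O$, trivially on the residue field. Conditions {\bf M1} and {\bf M2}
concern a truncation of fixed length, so they hold in the limit. We get
a model of level $N$ and infinite length over $k^*$. By the remark in
Sect.\,\ref{S3.1}, its fields of invariants give a finite tower
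$K_0^{(N)}\subset\dots\subset K_N^{(N)}$.

Now fix $n$ and apply the same construction to the fields $K_n^{(N)}$,
$N\ge n$. The inclusions, the actions, the relations between the
uniformisers and conditions {\bf M1}, {\bf M2} pass to the limit. The
resulting field $K_n$ is totally ramified of degree $p^n$ over $K_0$.
The group $G/H_n$ acts faithfully on $K_n$ and fixes $K_0$, so it is
the Galois group. This is a tower over $k^{**}$. Finally, extend
scalars from $W(k^{**})$ to $W(\Omega)$ and complete, where $\Omega$ is
an algebraic closure of $k^{**}$.
\end{proof}

If $k$ is finite then $k^{**}=k$, and we already have a tower over $k$.
In general we shall descend by means of full faithfulness.

\subsection{Full faithfulness}\label{S4.3}

Let $L/K$ be as in Sect.\,\ref{S4.1}, with $G=G_1$, and let $t=(\pi_n)$
be a uniformiser of $X$. Let $C$ be a completed algebraic closure of
$L$, with the valuation $v$ such that $v(\pi_0)=1$. For $m\le n$, write
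$\pi_m=P(\pi_n)$ with $P\in T^{p^{n-m}}S^\times$. As in Lemma
\ref{L2.2}a), for $y\in C$ with $v(y)>0$ we have
\begin{equation}\label{E4.1}
v(P(y)-\pi_m)=\sum_{g\in H_m/H_n}v(y-g\pi_n)\,.
\end{equation}

We use the tilt $C^\flat=\varprojlim_{x\mapsto x^p}C$, the projection
$x\mapsto x^\sharp\in C$, and the tilting correspondence \cite{Sc}. In
characteristic $p$ we have $C^\flat=C$. The next lemma is well known
for strictly APF extensions \cite[Sect.\,4]{W2}. We give a proof which
covers the general case.

\begin{Lem}\label{L4.3}
The limits $x^{(n)}=\lim_l x_l^{p^{l-n}}$ exist and define a field
embedding $X\to C^\flat$, $x\mapsto(x^{(n)})_n$. The completion
$\hat L$ is perfectoid, and $\hat L^\flat$ is the completed perfect
closure $F$ of $X$.
\end{Lem}

\begin{proof}
Let $x\ne0$. As $x_l$ is the norm of $x_{l+1}$, we have
$v(x_{l+1}^p/x_l-1)\ge i_{l+1}/p^{l+1}$. Since $v(p)\ge1$, the binomial
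formula gives, for $l\ge n$,
$$v\bigl((x_{l+1}^p/x_l)^{p^{l-n}}-1\bigr)\ge
\min_{s\ge0}\,(i_{l+1}/p^{n+1+s}+s)\,.$$
So the limits exist, and
$$p^nv(x^{(n)}/x_n-1)\ge a_n:=\min\{i_{n+1}/p,\ p^n\}\,.$$
The map is multiplicative. By {\bf F2}, $x\mapsto x^{(n)}\bmod p$ is
additive on $\O_X$. So we have an embedding of valued fields.

We show that the homomorphism $\sharp:\O_F\to\O_{\hat L}/\pi_0$ is
surjective. Its image contains $k$ and all $t^{(n)}$. By \eqref{E4.1},
$$v(P(t^{(n)})-\pi_m)\ge\int_{H_m\setminus H_n}\min\{a_n,i(g)\}\,dg\,.$$
The right-hand side tends to infinity with $n$, because $G$ is APF. So
the image contains all $\pi_m$, and surjectivity follows. Hence
$\hat L$ is perfectoid, and $\O_F\to\O_{\hat L^\flat}$ is surjective
modulo $t$. By completeness, $F=\hat L^\flat$.
\end{proof}

We also need two classical theorems. By Ax \cite{Ax}, the invariants in
$C$ of a closed subgroup of $\Gamma_K$ form the completed perfect
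closure of its fixed field. By Tate \cite[Sect.\,3.3]{Ta}, if
$\operatorname{char}K=0$ and $\chi:\Gamma_K\to\Z_p^\times$ is a
continuous character with infinite image on inertia, then no
$a\in C^\times$ satisfies $\tau a=\chi(\tau)a$ for all $\tau$.

\begin{Prop}\label{P4.4}
Let $L/K$ and $L'/K'$ be infinite Galois APF extensions. Let
$\theta:X(L/K)\to X(L'/K')$ be an isomorphism which carries $\Gal(L/K)$
onto $\Gal(L'/K')$. Then $\theta$ is induced by a unique isomorphism
$L\to L'$ taking $K$ onto $K'$.
\end{Prop}

\begin{proof}
An automorphism of the pair $(L,K)$ which is trivial on $X(L/K)$ is
trivial on $\hat L^\flat$ by Lemma \ref{L4.3}, hence on $L$. This
proves uniqueness.

For existence we may replace the Galois groups by their wild inertia
subgroups. Indeed, $\theta$ respects these, and by uniqueness the
resulting isomorphism is equivariant for the full groups. So assume
$G=G_1$. Use $\theta$ to identify the two pairs $(X,G)$. Then
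$\hat L^\flat=F=\hat L'^\flat$. We mark the objects attached to $L'$
with a prime.

If $\operatorname{char}K'=p$, then $F=\hat L'$ has a $G$-invariant
element $x$ with $0<v(x)<\infty$. If also $\operatorname{char}K=0$,
then all $(x^{1/p^n})^\sharp$ lie in $\hat L^G=K$. This is impossible,
as $K$ is discretely valued. So $K$ and $K'$ have the same
characteristic.
\medskip

$\bullet$ \emph{Characteristic $0$} (compare the uniqueness of the
Galois-fixed point of the Fargues--Fontaine curve \cite[Ch.\,10]{FF}).
Identify $C^\flat$ and $C'^\flat$ over $F$. Both $\Gamma_K$ and
$\Gamma_{K'}$ become the group $\Gamma$ of all continuous lifts of $G$
to $C^\flat$, and their inertia subgroups agree. Let
$\epsilon,\epsilon'\in C^\flat$ be compatible systems of primitive
$p^n$-th roots of unity in $C$ and in $C'$.

The group $\Gamma$ acts on $\log(\epsilon'^{\,\sharp})\in C$ through
the cyclotomic character of $K'$. By Tate's theorem this element is
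$0$. So $\epsilon'^{\,\sharp}$ is a root of unity of $p$-power order.
For a suitable choice of $\epsilon$, we get $\epsilon'=\epsilon^{p^s}$
with $s\in\Z$. Recall that
$$\O_C=W(\O_{C^\flat})\Big/\Bigl(\sum_{0\le j<p}[\epsilon^{j/p}]\Bigr)\,,$$
and similarly for $C'$. So the $s$-th power of Frobenius induces a
$\Gamma$-equivariant isomorphism $C\to C'$, whose tilt is
$x\mapsto x^{p^s}$. By Ax's theorem it maps each $K_n$ onto $K'_n$.
Hence $x\mapsto x^{p^s}$ maps $X$ onto $X$. So $s=0$, and our
isomorphism induces $\theta$.
\medskip

$\bullet$ \emph{Characteristic $p$.} Now $L$ and $L'$ are dense in
$F\subset C$. Let $s:F\to C$ be a $k$-linear embedding which preserves
$v$. We claim that
\begin{equation}\label{E4.2}
v(s\pi_0-\pi_0)=v(s\pi_0'-\pi_0')\,.
\end{equation}
If $st\in Gt$, then $s\in G$ and both sides are infinite. Otherwise
$v(st-gt)$ is bounded on the compact group $G$. By \eqref{E4.1},
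$$v(s\pi_0-\pi_0)
=p^{-n}\sum_{g\in G/H_n}v\bigl(s\pi_n^{p^n}-g\pi_n^{p^n}\bigr)\,.$$
Since $\pi_n^{p^n}\to t$, this equals $\int_Gv(st-gt)\,dg$. The same
holds for $\pi_0'$, which proves \eqref{E4.2}.

By Ax's theorem, $\pi'_0=\sum_a\alpha_a\pi_0^a$. Here
$\alpha_a\in k^\times$, and $a$ runs over a subset of
$\Z[1/p]\cap[1,\infty)$ with finitely many elements below any bound.
For $y\in C^\times$ with $v(y)>0$, the $k$-embedding
$\pi_0\mapsto\pi_0(1+y)$ of $K$ extends to $L$, and then to $F$. By
\eqref{E4.2},
\begin{equation}\label{E4.3}
v\Bigl(\sum_a\alpha_a\pi_0^a\bigl((1+y)^a-1\bigr)\Bigr)=1+v(y)\,.
\end{equation}
The term with index $a$ has valuation $a+p^{v_p(a)}v(y)$. Suppose some
$a$ is not an integer. Then its term has valuation $<1+v(y)$ for all
large $v(y)$. On a bounded interval of such values $v(y)$, only
finitely many terms can have valuation $<1+v(y)$. Their valuations are
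distinct affine functions of $v(y)$, so they are pairwise different for
a suitable $y$. This contradicts \eqref{E4.3}.

Thus $\pi_0'$ is a uniformiser of $K$, and $K'=K$. By Krasner's lemma,
both $L$ and $L'$ equal the separable closure of $K$ in $F$. The
identity map of this field induces $\theta$.
\end{proof}

\subsection{The proof of the Main Theorem}\label{S4.4}

By {\bf F1} and Proposition \ref{P4.4}, it remains to realise a given
infinite APF group $G\subset\Aut k((t))$.

Suppose first that $G=G_1$. Take the tower over $\Omega$ from
Proposition \ref{P4.2}, and identify its field of norms with
$\Omega((t))$ by Lemma \ref{L4.1}. The group $\Aut(\Omega/k)$ acts on
the coefficients of $\Omega((t))$ and commutes with $G$. By Proposition
\ref{P4.4}, it acts on $L$ and commutes with $G$ there. This action
preserves each $K_n$ and fixes $\pi_n$. By {\bf F2}, it acts on an
expansion $\sum_j[a_j]\pi_n^j$ through the $a_j\in\Omega$.

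Since $k$ is perfect, it is the fixed field of $\Aut(\Omega/k)$. So the
invariants in $K_n$ are the expansions with all $a_j\in k$. They form a
$G$-stable local field with uniformiser $\pi_n$ and residue field $k$.
These fields are a tower over $k$, and Lemma \ref{L4.1} gives the
required extension.

In general, $G_1$ is an open normal APF subgroup of $G$. Realise it as
$\Gal(L/K')$. By Proposition \ref{P4.4}, its action extends to a
faithful action of $G$ on $L$ which preserves $K'$. The finite group
$G/G_1$ then acts faithfully on $K'$. Let $K$ be its fixed field. Then
$K$ is a local field, and $L/K$ is Galois with group $G$. By {\bf F1},
$L/K$ is APF with field of norms $k((t))$. The theorem is proved. \qed

\section{Applications to ramification theory}\label{S5}

\subsection{Recognition of Galois groups}\label{S5.1}

The Main Theorem and {\bf F3} give the following.

\begin{Cor}\label{C5.1}
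Let $G\subset\Aut\K$ be an infinite APF group. Then the group of all
lifts of its elements to $\K_{sep}$ is the absolute Galois group of a
local field $K$. Under this identification,
$\Gamma_\K^{(x)}=\Gamma_\K\cap\Gamma_K^{(\varphi(x))}$ for all $x\ge0$.
\end{Cor}

Now let $k$ be finite, and set $\G=\Gamma_\K(p)=\Gal(\K(p)/\K)$. By
\cite[Theorem A]{Ab1}, every continuous automorphism of $\G$ which
preserves all $\G^{(v)}$ is induced by an automorphism of $\K(p)$
preserving $\K$. This lets us state our result in terms of groups.

\begin{Thm}\label{T5.2}
Let $\Pi$ be a pro-$p$ group containing $\G$ as a closed normal
subgroup of infinite index with trivial centraliser. Assume all
$\G^{(v)}$ are normal in $\Pi$. Let $\Pi_n$ be the kernel of the action
of $\Pi$ on $(\G/\G^{(n)})^{ab}$. The following are equivalent:

{\rm a)} $\sum_n(\Pi:\Pi_n)^{-1}=\infty$;

{\rm b)} there are an infinite Galois APF $p$-extension $L/K$ of a
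local field and an isomorphism $\Pi\simeq\Gamma_K(p)$ which restricts
to an isomorphism of filtered groups $\G\simeq\Gamma_{X(L/K)}(p)$.

Every local field $K$ with residue field $k$ occurs in this way.
\end{Thm}

\begin{proof}
Conjugation by $\tau\in\Pi$ is induced by an automorphism $\mu_\tau$ of
$\K(p)$ preserving $\K$. It is unique. Indeed, an automorphism which
centralises $\G$ fixes $1+\mathfrak m_\K$ by class field theory. So it
lies in the centre of the non-abelian free pro-$p$ group $\G$, which is
trivial. Hence $\tau\mapsto\mu_\tau$ identifies $\Pi$ with the group of
all lifts to $\K(p)$ of a subgroup $G\simeq\Pi/\G$ of $\Aut\K$.

By class field theory, $(\G/\G^{(n)})^{ab}$ is the pro-$p$ completion
of $\K^\times/(1+\mathfrak m_\K^n)$. For $n\ge2$, an automorphism $g$
of $\K$ acts trivially on this group iff $i(g)\ge n$. So
$\Pi_n/\G=G_n$ for $n\ge2$. The subgroups $\Pi_n$ are closed and of
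finite index, hence open. Therefore $G$ is compact, and a) says that
$G$ is APF.

If a) holds, realise $G$ as $\Gal(L/K)$. As $G$ is a pro-$p$ group,
{\bf F3} identifies $\Gamma_K(p)$ with the same group of lifts. The
topologies agree, because both compact groups act continuously and
faithfully on $\G$. This gives b). Conversely, if b) holds, the
computation of $\Pi_n$ applied to $X(L/K)$ gives a), by {\bf F1}. For
the last assertion, take a totally ramified $\Z_p$-extension of $K$.
\end{proof}

\subsection{Restrictions on groups of automorphisms}\label{S5.2}

Let $k$ again be any perfect field of characteristic $p$.

\begin{Cor}\label{C5.3}
Let $G=G_1\subset\Aut\K$ be an infinite APF group. If $\chi$ is the
character of a continuous finite-dimensional complex representation $V$
of $G$, then
$$\int_Gi(g)\bigl(\chi(1)-\chi(g)\bigr)\,dg\in\Z\,.$$
\end{Cor}

\begin{proof}
The integral equals $\sum_{n\ge1}(G:G_n)^{-1}\dim(V/V^{G_n})$. By the
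Main Theorem and {\bf F1}, this is the Swan conductor of a Galois
representation of a local field. It is an integer by Artin's theorem
\cite[Ch.\,VI]{Se}.
\end{proof}

For $G\simeq\Z_p$ with generator $g$, the APF condition is automatic,
since $i(g^p)\ge p\,i(g)$. In this case the corollary gives Sen's
congruences $i(g^{p^n})\equiv i(g^{p^{n-1}})\bmod p^n$.

\begin{Cor}\label{C5.4}
Let $G\subset\Aut\K$ be infinite and compact. Then either $G$ comes
from an APF extension of a local field, or $(G:G_n)/n\to\infty$.
\end{Cor}

\begin{proof}
The terms of a convergent non-increasing positive series are $o(1/n)$.
\end{proof}

\end{document}
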